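\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

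\begin{document}
\title{On the $\mu$-invariants of Kato's zeta elements in twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23 (Primary); 11F67 (Secondary)}
\keywords{Iwasawa theory, Kato's zeta elements, Greenberg's conjecture, modular symbols}

\begin{abstract}
Let $E/\Q$ be an elliptic curve and $\varepsilon>0$. For every large prime $p$, we prove that the cyclotomic $p$-adic $L$-functions of \emph{all} quadratic twists of $E$ of conductor at most $p^{1-\varepsilon}$ have $\mu=0$, with $\lambda$ bounded by a fixed power of $p$. For $E$ without complex multiplication, this gives the mod $p$ non-vanishing of Kato's zeta elements, Greenberg's conjecture and Conjecture A of Coates--Sujatha for all these twists. The result is a case of a uniform bound for all Dirichlet twists and all branches of a newform of weight two. Under a hypothesis implied by the generalized Riemann hypothesis, we also prove $\mu=0$ for an arbitrary elliptic curve once $p$ is slightly larger than the inverse square of its real period.
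\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $p\geq5$ be a prime. Kim, Lee and Ponsinet \cite{klp} adapted the congruence method of Greenberg--Vatsal \cite{gv} to Kato's main conjecture \cite{kato}. Their theorem assumes that one zeta element is non-zero modulo $p$. This assumption is a weak form of Greenberg's $\mu=0$ conjecture \cite[Conjecture 1.11]{greenberg}, and it implies Conjecture A of Coates--Sujatha \cite{cs}. The purpose of this article is to prove it for families of forms which grow with $p$.

The closest earlier results concern one \emph{fixed} form of weight two, as $p$ tends to infinity.
\begin{itemize}
\item Chakravarthy \cite{cha} proved $\mu\leq1$ for an elliptic curve, by bounding the size of modular symbols.
\item Geng and Zhai \cite{gz} proved $\mu=0$ for an elliptic curve, with $\lambda<\exp(p^{4/5})$.
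\item Pa\c{s}ol and \c{T}urca\c{s} \cite{pt} bounded the mean of the $\mu$-invariants over the Galois orbit of a newform and a branch. Their bound is about $0.88$ for a form without complex multiplication. They deduced $\mu=0$ for an elliptic curve over a fixed abelian field, under a congruence condition on $p$.
\end{itemize}
We allow the level to be as large as any fixed power of $p$, and obtain the following statement.
\begin{quote}
Twist a newform of weight two by a character of conductor $M\leq p^{A}$. On every branch, the mean of the $\mu$-invariants over the Galois orbit is at most
\[
\frac{\log(Mp)}{2\log p}+o(1).
\]
In particular, $\mu=0$ for every quadratic twist of an elliptic curve with $M\leq p^{1-\varepsilon}$.
\end{quote}
Here, as in the abstract, the conductor of a twist means the conductor of the character. We do not prove the $\mu=0$ conjecture in general. Our method gives no vanishing at primes which are small compared with the height of the form.

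We follow the plan of \cite{gz}: find a non-zero difference of two coefficients of a Mazur--Tate element which is too small to be divisible by $p$. Over a larger coefficient field we take its norm, as in \cite{pt}. A coefficient is a sum of $p-1$ modular symbols, and the sieve used in those papers saves only a power of the logarithm of the denominator. This forces the denominator to be exponentially large in a power of $p$. We need two new estimates, both at a denominator $p^n$ with $n$ \emph{bounded}.

The first is square-root cancellation in the sum of $p-1$ symbols, uniformly in the level. It rests on a power saving in a unipotent mixing problem. For earlier work on this problem and on the corresponding second moment, see \cite{bm,assing,bbmm}. Polynomial rates for real unipotent flows are due to Lindenstrauss--Mohammadi--Wang \cite{lmw}. We give a direct argument, which compares two exponents. The relative position of two points with level $R$ structure takes about $R^3$ values. Amplification in the style of Iwaniec--Sarnak \cite{is} shows that only about $R$ of them produce a correlation. A count in the style of Linnik's basic lemma, applied along Hecke correspondences as in Khayutin's work \cite{khayutin}, shows that a typical position has probability at most about $R^{-3/2}$.

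The second is that the differences are non-zero with probability at least $p^{-\varepsilon}$. As in \cite{gz}, we correlate with a short Fourier sum. Our frequencies are primes of size $p$, and we control their additive relations by a number field version of the product set argument of Bourgain--Konyagin--Shparlinski \cite{bks}.

The sections are arranged as follows.
\begin{enumerate}
\item The remainder of this section fixes the conventions for modular symbols and $p$-adic $L$-functions.
\item In \S\ref{sec:main}, we state the theorems and apply them to zeta elements.
\item In \S\ref{sec:teich}, we count Teichm\"uller units satisfying small linear relations.
\item In \S\ref{sec:large} and \S\ref{sec:second}, we prove the first estimate.
\item In \S\ref{sec:nonzero}, we prove the second estimate.
\item In \S\ref{sec:proofs}, we deduce the theorems on $\mu$-invariants.
\end{enumerate}

\begin{notation}
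We write $e(z)=e^{2\pi iz}$ and $\Z_p^\times=\Delta\times\Gamma$, where $\Delta=\mu_{p-1}$ and $\Gamma=1+p\Z_p$. If $x\in\Z_p$, then $x/p^n$ is read in $\Q/\Z$. The symbol $\EE$ denotes a uniform average. The standard fundamental domain of $\SL(\Z)$ is $\cF$, and $\mathrm{dist}$ is the hyperbolic distance. We put $n(x)=\mat1x01$. The largest absolute value of an entry of a matrix $J$ is $|J|$, and its adjugate is $\adj J$.
\end{notation}

\subsection{Modular symbols}
Let $g=\sum a_me(mz)$ be a normalized newform of weight two, level $N$ prime to $p$, and character $\chi_g$. Its coefficients satisfy $|a_m|\leq d(m)\sqrt m$, where $d(m)$ is the number of divisors of $m$. The Eichler integral
\[
\Phi_g(z)=2\pi i\int_{i\infty}^zg(w)\,dw=\sum_{m\geq1}\frac{a_m}{m}e(mz)
\]
extends to the cusps. Let $q=p^n$ with $n\geq2$, and let $g^*=\sum\overline{a_m}e(mz)$. For a unit $a$ modulo $q$ put $a^\#=-(Na)^{-1}$. The Fricke involution gives
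\begin{equation}\label{eq:fricke}
\Phi_g\Big(\frac aq\Big)=\Phi_g\Big(\frac aq+iy\Big)-w\,\Phi_{g^*}\Big(\frac{a^\#}q+\frac{i}{Nq^2y}\Big)\qquad(y>0),
\end{equation}
where $|w|=1$ and $w$ is independent of $a$ and $y$; see \cite[(4)]{pt}. For a complex character $\chi$ of $\Delta$ we put
\[
S(a)=\sum_{\eta\in\Delta}\chi(\eta)\Phi_g(\eta a/q),\qquad \cD(a,t)=S(a)-S(a+tq/p).
\]
We regard $\cD$ as a random variable, with $a$ uniform in $(\Z/q)^\times$ and $t$ uniform in $\Z/p$.

\begin{assu}\label{assu}
For every real $x\geq p$, we have
\[
\sum_{x<\ell\leq2x,\ \ell\text{ prime}}|a_\ell|\geq x^{3/2}(\log x)^{-2}.
\]
\end{assu}
For a fixed newform $f$, Rankin--Selberg theory gives $\sum_{\ell\leq x}|a_\ell(f)|^2/\ell\sim x/\log x$. Since $|a_\ell(f)|\leq2\sqrt\ell$, Assumption \ref{assu} holds for all twists of $f$ by characters of conductor at most $p^A$, once $p$ is large in terms of $f$ and $A$. Under the Riemann hypothesis for $L(g\times g^*,s)$, it holds for every $g$ of level at most $p^A$, once $p$ is large in terms of $A$ \cite[Theorem 5.15]{ik}.

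\subsection{$p$-adic $L$-functions}\label{subsec:padic}
Fix a newform $f$ of weight two and level $N_f$, with coefficient field $K_f$. By the theorems of Manin and Shimura, there are periods $\Omega^\pm$ such that
\[
s_f^\pm(r)=\big(\Phi_f(r)\pm\Phi_f(-r)\big)/2\Omega^\pm
\]
is an integer of $K_f$ for all $r\in\Q$. Its conjugates are given by the same formula for the conjugate forms, with suitable periods.

Let $\psi$ be a primitive character of conductor $M$ prime to $pN_f$. Then $g=f\otimes\psi$ is a newform of level $N_fM^2$. Put $K=K_f(\psi,\chi)$, take the sign $\pm=\psi\chi(-1)$, and define
\[
\Theta_n(a)=\sum_{\eta\in\Delta}\sum_{b\bmod M}\chi(\eta)\overline{\psi}(b)\,s_f^\pm\Big(\frac{\eta a}{p^n}+\frac bM\Big)\in\mathcal O_K .
\]
With $\tau(\overline\psi)$ the Gauss sum, we have
\begin{equation}\label{eq:theta}
\Theta_n(a)=\tau(\overline\psi)S(a)/\Omega^\pm.
\end{equation}
Let $v\mid p$ be a place of $K$, normalized by $v(p)=1$. If $g$ is ordinary at $v$, with unit root $\alpha$, then the $\chi$-branch $L_v\in\mathcal O_{K_v}[[\Gamma]]$ of its $p$-adic $L$-function \cite{mtt} is the measure
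\begin{equation}\label{eq:measure}
L_v(a+p^n\Z_p)=\alpha^{-n}\Theta_n(a)-\chi_g(p)\alpha^{-n-1}\Theta_{n-1}(a)\qquad(a\in\Gamma,\ n\geq2).
\end{equation}
We denote its Iwasawa invariants by $\mu_v$ and $\lambda_v$, with $\mu_v$ measured by $v$.

For an elliptic curve with good reduction at $p$, the \emph{$p$-adic $L$-functions} are taken on the trivial branch and normalized by the N\'eron period. There is one if $p$ is ordinary. If $p$ is supersingular, there are Pollack's two functions $L_p^\pm$ \cite{pollack}.

\begin{lem}\label{lem:criterion}
Let $a\equiv a'\pmod{p^{n-1}}$ be units, and put $d=\Theta_n(a)-\Theta_n(a')$.
\begin{enumerate}
\item If $v$ is ordinary, then $\mu_v\leq v(d)$. If moreover $v(d)=0$, then $\lambda_v<p^{n-1}$.
\item Suppose that $\chi=1$, that $g$ belongs to an elliptic curve supersingular at $p$, and that $\Omega^\pm/\tau(\overline\psi)$ is its N\'eron period up to a $p$-adic unit. If $v(d)=0$, then the signed $p$-adic $L$-function attached to the parity of $n$ has $\mu=0$ and $\lambda<p^{n-1}$.
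\end{enumerate}
\end{lem}
\begin{proof}
Compare \cite[\S2]{gz}. Since $\Theta_n(\eta a)=\overline\chi(\eta)\Theta_n(a)$, we may assume $a,a'\in\Gamma$. By \eqref{eq:measure}, $\alpha^{-n}d$ is a difference of two values of $L_v$, so $\mu_v\leq v(d)$. A measure with non-zero image in $\overline{\mathbb F}_p[\Gamma/\Gamma^{p^{n-1}}]$ has $\mu=0$ and $\lambda<p^{n-1}$. This proves (1). In (2), the Mazur--Tate element $\sum_a\Theta_n(a)[a]\in\Z_p[\Gamma/\Gamma^{p^{n-1}}]$ is a multiple of the image of the signed function \cite[Proposition 6.18]{pollack}, and the same reasoning applies.
\end{proof}

\section{Main results and applications}\label{sec:main}
\subsection{The statements}
\begin{thm}\label{thm:main}
Fix a newform $f$ of weight two, $A\geq1$ and $\varepsilon>0$. The following statements hold for all sufficiently large $p$, all primitive $\psi$ of conductor $M\leq p^A$ prime to $pN_f$, and all $\chi$.
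\begin{enumerate}
\item We have
\[
\sum_{v\mid p\ \mathrm{ordinary}}\frac{[K_v:\Q_p]}{[K:\Q]}\,\mu_v\leq\frac{\log(Mp)}{2\log p}+\varepsilon.
\]
\item Suppose that $M\leq p^{1-\varepsilon}$, that $K$ has a single place $v$ above $p$, and that $v$ is ordinary. Then $\mu_v=0$ and $\lambda_v<p^C$, where $C$ depends only on $\varepsilon$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:twists}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let $E/\Q$ be an elliptic curve, and let $p$ be sufficiently large in terms of $E$ and $\varepsilon$. Then for every fundamental discriminant $D$ with $|D|\leq p^{1-\varepsilon}$, the $p$-adic $L$-functions of the twist $E^D$ have $\mu=0$ and $\lambda<p^C$.
\end{thm}

These two theorems are unconditional. The next one is uniform over all curves which satisfy Assumption \ref{assu}.

\begin{thm}\label{thm:curves}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let $E/\Q$ be an elliptic curve of conductor $N$ with newform $g$, and let $\Omega$ be the least positive real period of $2\pi ig(z)\,dz$ on $X_0(N)$. Let $p\nmid N$ satisfy Assumption \ref{assu} and
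\[
p\geq C\max(N^\varepsilon,\Omega^{-2-\varepsilon}).
\]
Then the $p$-adic $L$-functions of $E$ have $\mu=0$ and $\lambda<p^C$.
\end{thm}

All three are deduced in \S\ref{sec:proofs} from the following analytic statement.

\begin{thm}\label{thm:analytic}
Let $A\geq1$ and $\varepsilon>0$. Fix $n\geq n_0(A,\varepsilon)$, and let $p\geq p_0(A,\varepsilon,n)$. Let $g$ be a newform of weight two and level $N\leq p^A$ prime to $p$, satisfying Assumption \ref{assu}. Then for every $\chi$:
\begin{enumerate}
\item $\EE|\cD|^2\leq p^{1+\varepsilon}$;
\item $\Pr(\cD\neq0)\geq p^{-\varepsilon}$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is proved in \S\ref{subsec:second}, and part (2) in \S\ref{subsec:holder}.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The range $M\leq p^{1-\varepsilon}$ is the natural limit of an argument by size. By \S\ref{sec:nonzero}, the root mean square of the differences of $\Theta_n$ is at least $(Mp)^{1/2}p^{-\varepsilon}$. It therefore exceeds $p$ when $M>p^{1+3\varepsilon}$.
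\item Let $E$ be semistable, with height $h(E)=\max(|c_4|^3,c_6^2)$. Non-zero N\'eron periods have size $\gg h(E)^{-1/12}$, and both the Manin constant and the degrees of cyclic isogenies are bounded. Hence $\Omega\gg h(E)^{-1/12}$, and the range in Theorem \ref{thm:curves} includes $p\gg_\varepsilon h(E)^{1/6+\varepsilon}$.
\end{enumerate}
\end{rem}

\subsection{Applications to Kato's zeta elements}
Let $\Q_\infty$ be the cyclotomic $\Z_p$-extension of $\Q$. We use the notation of \cite[\S1]{klp} for zeta elements and Iwasawa cohomology.

\begin{cor}\label{cor:kato}
Let $E'$ be either a twist $E^D$ as in Theorem \ref{thm:twists}, where $E$ has no complex multiplication, or a curve as in Theorem \ref{thm:curves} with surjective mod $p$ representation.
\begin{enumerate}
\item The dual Selmer group of $E'$ over $\Q_\infty$ has $\mu=0$ and $\lambda<p^C$. If $p$ is supersingular, this is meant for both signed Selmer groups.
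\item The dual fine Selmer group of $E'$ over $\Q_\infty$ is finitely generated over $\Z_p$.
\item For every newform $g$ of weight two and level prime to $p$ which is congruent to $E'$ at a prime above $p$,
\[
\mu\big(\mathbb H^1(j_*T_{g,0}(1))/\mathbf z_{\mathrm{Kato}}(g,0,1)\big)=\mu\big(\mathbb H^2(j_*T_{g,0}(1))\big)=0 .
\]
\end{enumerate}
\end{cor}
\begin{proof}
The $p$-adic representation of $E'$ is surjective. In the first case this follows from Serre's theorem \cite{serre} for $E$, since twisting does not change the commutator subgroup of the image. The characteristic ideals in (1) then contain the $p$-adic $L$-functions \cite[Theorem 17.4]{kato}, \cite[Theorem 1.3]{kobayashi}. This gives (1). The fine Selmer group is a subgroup of these Selmer groups, which gives (2).

Each $p$-adic $L$-function is the image of the zeta element under a linear map to $\Z_p[[\Gamma]]$; see \cite[\S17.13]{kato} and \cite[Theorem 6.3]{kobayashi}. So the zeta element of $E'$ is not divisible by $p$. This is the hypothesis of \cite[Theorem 2.1]{klp}, whose first conclusion is (3).
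\end{proof}

\begin{rem}
Let $E$ have no complex multiplication. Decomposing into twists, we obtain Conjecture A for $E$, and Greenberg's conjecture if $p$ is ordinary, over all multiquadratic fields of conductor at most $p^{1-\varepsilon}$ at once.
\end{rem}

\section{Teichm\"uller units with small relations}\label{sec:teich}
\begin{lem}\label{lem:pencil}
Let $C\geq1$ and $\delta>0$. There is $\nu=\nu(C,\delta)$ such that, for all large $p$ and all $z\in\Z_p$, at most $p^\delta$ elements $\eta\in\Delta$ satisfy a congruence
\[
m_0\eta\equiv m_1+m_2z\pmod{p^\nu},\qquad m_i\in\Z,\quad|m_i|\leq p^C,\quad m_0\neq0.
\]
\end{lem}
\begin{proof}
Fix an integer $j>\max(2,2/\delta)$. Implied constants in this proof depend only on $C$ and $j$. For each $\eta$ in question choose one congruence, and put $L_\eta(X)=(m_1+m_2X)/m_0$.

\emph{Step 1: passage to a number field.} Whenever $\eta_1\cdots\eta_j=\eta_1'\cdots\eta_j'$, clear denominators in $\prod L_{\eta_i}-\prod L_{\eta'_i}$. This gives a polynomial $P\in\Z[X]$ of degree at most $j$, with coefficients $p^{O(1)}$ and with $P(z)\equiv0\pmod{p^\nu}$. We claim that all these $P$ have a common root $\theta$, of degree at most $j$ and multiplicative height $p^{O(1)}$, such that the $L_\eta(\theta)$ are non-zero and distinct.

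If all the $P$ are zero, take the least integer $\theta>2p^{2C}$. Otherwise some non-zero $P$ has a primitive irreducible factor $P_0$, with coefficients $p^{O(1)}$ and $v_p(P_0(z))\geq\nu/j-O(1)$. Let $\theta$ be a root of $P_0$. The resultant of $P_0$ with any of the $P$ has size $p^{O(1)}$ and valuation at least $\nu/j-O(1)$. So it vanishes if $\nu$ is large. Conversely, an integer polynomial vanishing at $\theta$ is divisible by $P_0$, so its value at $z$ has valuation at least $\nu/j-O(1)$. The elements of $\Delta$ are non-zero and distinct modulo $p$, and the claim follows.

Thus $\cA=\{L_\eta(\theta)\}$ is a subset of $\Q(\theta)^\times$ whose elements have height $p^{O(1)}$, and there are fewer than $p$ products of $j$ of its elements.

\emph{Step 2: growth of products.} In a field of bounded degree, an integral ideal of norm $p^{O(1)}$ has $p^{o(1)}$ divisors. Also, by Northcott's theorem, the non-zero vectors of the logarithmic unit lattice have length $\gg1$. So each fractional ideal is generated by at most $(\log p)^{O(1)}$ elements of $\cA$.

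Let $\sigma>0$ be small. For integral ideals $\mathfrak a,\mathfrak b$, let $\cA(\mathfrak a,\mathfrak b)$ consist of the $x\in\cA$ whose numerator ideal is divisible by $\mathfrak a$ and whose denominator ideal is divisible by $\mathfrak b$. Choose $\mathfrak a,\mathfrak b$ to maximize $|\cA(\mathfrak a,\mathfrak b)|\,\Nm(\mathfrak{ab})^\sigma$, and call the resulting set $\cA'$. Then $|\cA'|\geq|\cA|p^{-O(\sigma)}$. Write the numerator and denominator of $x\in\cA'$ as $\mathfrak a\mathfrak n_x$ and $\mathfrak b\mathfrak d_x$.

By maximality, an ideal $\mathfrak c$ divides $\mathfrak n_x$ for a proportion at most $(\Nm\mathfrak c)^{-\sigma}$ of the $x\in\cA'$. Summing over the divisors of $\mathfrak d_{x'}$, we see that $\gcd(\mathfrak n_x,\mathfrak d_{x'})$ has norm larger than $p^\sigma$ for a proportion at most $p^{-\sigma^2+o(1)}$ of the pairs $(x,x')$. So for at least half of the tuples $(x_i)\in(\cA')^j$, the ideal $\gcd(\prod\mathfrak n_{x_i},\prod\mathfrak d_{x_i})$ has norm at most $p^{j^2\sigma}$. This ideal and $\prod x_i$ together determine $\prod\mathfrak n_{x_i}$ and $\prod\mathfrak d_{x_i}$. Hence each product comes from at most $p^{O(\sigma)}$ such tuples. We obtain $|\cA|^j\leq p^{1+O(\sigma)}\leq p^2$ for small $\sigma$, and so $|\cA|\leq p^\delta$.
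\end{proof}

\section{Large values of oldforms}\label{sec:large}
In \S\S\ref{sec:large}--\ref{sec:nonzero}, $g$ is as in Theorem \ref{thm:analytic}, and $p$ is large in terms of all fixed parameters.

\subsection{Parameters}
Put $F(z)=\im(z)g(z)$. For $\sigma\in\SL(\Z)$ write $g|\sigma=\sum_{m\geq1}c_\sigma(m)e(mz/N)$. The slash operator has weight two and is trivial on scalars. A cusp form $h$ of weight two on $\Gamma_1(L)$ has $m$-th coefficient $\ll L^{O(1)}\|h\|d(m)\sqrt m$, where $\|h\|$ is its Petersson norm \cite{sy}. We apply this to $(g|\sigma)(Nz)$, using $\|g\|\ll N^{O(1)}$. It follows that there is a power $T\geq p$ of $p$, with exponent depending only on $A$, such that
\begin{equation}\label{eq:T}
N\leq T,\qquad|c_\sigma(m)|\leq Td(m)\sqrt m,\qquad|F|\leq T.
\end{equation}
Let $R=p^k$ be a power of $T$ whose exponent is a sufficiently large absolute constant. The exponent in $T^{O(1)}$ is always absolute and independent of this choice. Factors $p^{o(1)}$ are absorbed in $T^{O(1)}$.

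Let $u$ be a primitive row vector modulo $N$, and let $x\in\PP^1(\Z/R)$, also written as a row. Choose $\sigma\in\SL(\Z)$ whose bottom row reduces to $u$ and to $x$, and put
\[
g_{u,x}=g\big|\mat R001\sigma .
\]
This is well defined, and $g_{u,x}|\gamma=g_{u\gamma,x\gamma}$ for $\gamma\in\SL(\Z)$. The Hermite normal form gives
\begin{equation}\label{eq:hermite}
g_{u,x}=(g|\sigma')\Big|\begin{pmatrix}p^j&Nb\\0&p^{k-j}\end{pmatrix},\qquad0\leq j\leq k,\quad0\leq b<p^{k-j}.
\end{equation}
Here $x\mapsto(j,b)$ is injective. The bottom row of $\sigma'\in\SL(\Z)$ modulo $N$, and hence $g|\sigma'$, depends only on $u$ and $j$. In particular $g|\mat1b0R=g_{u_0,(1:b)}$ for all $b\in\Z$, where $u_0=(0,R)$.

Given $\Psi:\PP^1(\Z/R)\to\mathbb C$ with $|\Psi|\leq1$, and $\kappa\in\PGL(\Z/R)$, define
\[
G_{u,\kappa}=\EE_x\Psi(x)g_{u,x\kappa},\qquad G(z,\kappa)=\max_u\,\im(z)|G_{u,\kappa}(z)|.
\]
Let $\mathcal M_\ell$ be the set of integer matrices of determinant $\ell$. For a prime $\ell\nmid Np$, the form $g(Rz)$ has Hecke eigenvalue $a_\ell$. This reads $a_\ell g_{u,x}=\sum_Jg_{u\adj J,\,xJ^{-1}}|J$, with $J$ running over $\SL(\Z)\backslash\mathcal M_\ell$. Therefore
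\begin{equation}\label{eq:hecke}
G(\gamma z,\kappa)=G(z,\kappa\gamma),\qquad|a_\ell|G(z,\kappa)\leq\sum_{J\in\SL(\Z)\backslash\mathcal M_\ell}G(Jz,\kappa J^{-1}).
\end{equation}
By holomorphy, the values of $G$ and of $G^2$ at $z$ are bounded by absolute multiples of their integrals over the hyperbolic unit disc around $z$.

\subsection{Mean squares}
\begin{lem}\label{lem:strip}
We have
\begin{align}
\int_{\cF}\sum_\kappa G(z,\kappa)^2\,\frac{dx\,dy}{y^2}&\leq T^{O(1)}R^2,\label{eq:L2}\\
\sum_{b\bmod R}G(z+b,\kappa)^2&\leq T^{O(1)}(y+1/y)\qquad(y=\im z\geq3/R).\label{eq:unip}
\end{align}
\end{lem}
\begin{proof}
We first show that, for $1/R\leq y_1\leq1$,
\begin{equation}\label{eq:strip}
\int_{y_1}^\infty\int_0^{NR}|G_{u,\kappa}|^2\,dx\,dy\leq T^{O(1)}/y_1.
\end{equation}
It suffices to treat the terms with a given $j$ in \eqref{eq:hermite}. With $\rho=Np^{k-2j}$, their sum is
\[
\frac{p^{2j-k}}{|\PP^1(\Z/R)|}\sum_mc_{\sigma'}(m)\widehat\Psi(m)e(mz/\rho).
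\]
Here $\widehat\Psi$ is the finite Fourier transform of a function on $\Z/p^{k-j}$ bounded by $1$. So the sum of $|\widehat\Psi|^2$ over a period is at most $p^{2(k-j)}$. By Parseval's identity and \eqref{eq:T}, the integral of the square is at most
\[
T^{O(1)}R^{-1}p^{4j-2k}\rho\sum_md(m)^2|\widehat\Psi(m)|^2e^{-4\pi my_1/\rho}\leq T^{O(1)}\Big(1+\frac{\rho}{y_1p^{k-j}}\Big).
\]
This proves \eqref{eq:strip}. Now $G(z,\kappa n(b))=G(z+b,\kappa)$, and the group of the $n(b)$ has at most $R^2$ cosets. This gives \eqref{eq:L2}. The unit discs around the points $z+b$ overlap $O(1+y)$ times, which gives \eqref{eq:unip}.
\end{proof}

\subsection{Amplification}
The mean square \eqref{eq:L2} allows about $R^2$ large values. The Hecke operators reduce this to about $R$.

\begin{prop}\label{prop:large}
Let $z\in\cF$ with $\im z\leq T^4$. The set $\cA=\{\kappa:G(z,\kappa)\geq T^{-3}\}$ has at most $T^{O(1)}R$ elements.
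\end{prop}
\begin{proof}
Let $Z$ be a power of $T$ with absolute exponent, to be chosen. Put $X=R/Z$ and $L=X/T^5$. We may assume that $L\geq T$ and that $R$ exceeds any given absolute power of $TZ$.

\emph{Step 1: reduction to incidences.} Sum \eqref{eq:hecke} over $\kappa\in\cA$ and over primes $\ell\in(L,2L]$. By Assumption \ref{assu}, the mean value inequality and unfolding,
\[
T^{-4}|\cA|L^{3/2}\ll\int_\cF\sum_{\kappa'}G(w,\kappa')\,m(w,\kappa').
\]
Here $m(w,\kappa')$ counts the pairs $(\kappa,J)\in\cA\times\bigcup_\ell\mathcal M_\ell$ with $\kappa J^{-1}=\kappa'$ and $\mathrm{dist}(Jz,w)\leq1$.

Unfold again. Then $\int_\cF\sum_{\kappa'}m^2$ is bounded by a constant times the number of quadruples $(\kappa_1,\kappa_2,J_1,J_2)$, modulo the diagonal left action of $\SL(\Z)$ on $(J_1,J_2)$, with
\[
\kappa_1J_1^{-1}=\kappa_2J_2^{-1},\qquad\mathrm{dist}(J_1z,J_2z)\leq2.
\]
The matrix $P=(\adj J_2)J_1$ represents $\kappa_2^{-1}\kappa_1$, and $|P|\ll LT^4$. So $|P|\leq X$. A primitive $P$ comes from at most two classes of pairs $(J_1,J_2)$. Otherwise $P=\ell\gamma$, with $\gamma\in\SL(\Z)$ and $|\gamma|\ll T^4$, and $P$ comes from at most $\ell+1$ classes. These imprimitive matrices contribute at most $T^{O(1)}|\cA|L^2$.

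For $h\in\PGL(\Z/R)$, let $\Lambda_h\subset M_2(\Z)$ be the lattice of matrices congruent modulo $R$ to a multiple of $h$. It has index $R^3$. Poisson summation with a Fej\'er kernel shows that the number of $P\in\Lambda_h$ with $|P|\leq X$ is
\[
\ll X^4R^{-3}\,\#\{B\in M_2(\Z):|B|\leq Z,\ \tr(Bh)\equiv0\bmod R\}.
\]
Let $I(B)$ count the pairs in $\cA^2$ with $\tr(B\kappa_2^{-1}\kappa_1)\equiv0\pmod R$. By Cauchy--Schwarz and \eqref{eq:L2},
\begin{equation}\label{eq:amp}
|\cA|^2\leq T^{c_0}\Big(RZ|\cA|+Z^{-1}\sum_{|B|\leq Z}I(B)\Big),
\end{equation}
where $c_0$ is absolute and independent of $Z$. We shall prove that
\begin{equation}\label{eq:inc}
I(B)\leq Z^{-4}|\cA|^2+(TZ)^{O(1)}R|\cA|\qquad(0<|B|\leq Z).
\end{equation}
The sum in \eqref{eq:amp} is then $O(|\cA|^2)+(TZ)^{O(1)}R|\cA|$, and the choice $Z=T^{c_0+1}$ proves the proposition.

\emph{Step 2: the case $\det B\neq0$.} We use the standard Fourier bound for incidences of points and hyperplanes. Let $\widetilde\cA\subset M_2(\Z/R)$ be the preimage of $\cA$, of size $\varphi(R)|\cA|$. The bilinear form $\beta(v,v')=\tr(B(\adj v')v)$ has determinant $\pm(\det B)^2$, and
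\[
\varphi(R)^2I(B)=\EE_{s\bmod R}\sum_{v,v'\in\widetilde\cA}e(s\beta(v,v')/R).
\]
The $s$ with $\gcd(s,R)\geq Z^4$ have proportion at most $Z^{-4}$. For any other $s$, the kernel of $s\beta$ on $(\Z/R)^4$ has order $\ll Z^{20}$. The matrix $(e(s\beta(v,v')/R))$ then has operator norm $\ll R^2Z^{10}$, so the inner sum is $\ll R^2Z^{10}|\widetilde\cA|$. This gives \eqref{eq:inc}.

\emph{Step 3: the case of rank one.} Write $B=b_0vv'$, with $v$ a primitive column, $v'$ a primitive row and $b_0\in\Z$, all of size at most $Z$. For fixed $\kappa_2$, the condition $b_0v'\kappa_2^{-1}\kappa_1v\equiv0$ leaves at most $Z$ possibilities for $\kappa_1v\in\PP^1(\Z/R)$. Choose $\gamma\in\SL(\Z)$ with first column $v$ and $|\gamma|\leq Z$. The $\kappa_1$ with a given $\kappa_1v$ form fewer than $R$ cosets $\{\kappa\gamma n(b)\gamma^{-1}:b\bmod R\}$. We have
\[
G(z,\kappa\gamma n(b)\gamma^{-1})=G(\gamma^{-1}z+b,\kappa\gamma),\qquad Z^{-2}T^{-4}\ll\im\gamma^{-1}z\leq T^4.
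\]
By \eqref{eq:unip}, each coset contains at most $(TZ)^{O(1)}$ elements of $\cA$. This gives \eqref{eq:inc} again.
\end{proof}

\section{The second moment}\label{sec:second}
Assume $n\geq100k$, and write $q=QR$. Call $\eta\in\Delta$ \emph{exceptional} if $m\eta\equiv m'\pmod{p^{\lfloor n/2\rfloor}}$ for some integers $m,m'$, not both zero, of absolute value at most $R^5$. Put
\[
C(\eta,y)=\EE_{a\bmod q}F(a/q+iy)\overline{F(\eta a/q+iy)}.
\]

\begin{prop}\label{prop:mixing}
If $\eta$ is not exceptional and $T^{-1}\leq qy\leq T$, then $C(\eta,y)\ll T^{-1}$.
\end{prop}

\subsection{Relative positions}
Fix $\eta$ and $y$ as in Proposition \ref{prop:mixing}. For $0\leq a<q$, choose an integer $a'\equiv\eta a\pmod q$, and write
\[
z=a/Q+iRy=\gamma w,\qquad z'=a'/Q+iRy=\gamma'w',
\]
with $\gamma,\gamma'\in\SL(\Z)$ and $w,w'\in\cF$. The \emph{relative position} is
\[
h(a)=\gamma^{-1}\mat100\eta\gamma'\in\PGL(\Z/R).
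\]
Call $a$ \emph{bounded} if $\im w\leq T^4$ and $\im w'\leq T^4$. If $\im w>T^4$, then there is an integer $1\leq c\leq T^{-2}(Ry)^{-1/2}$ such that $ca/Q$ is within $T^{-2}(Ry)^{1/2}$ of an integer. The same holds for $w'$ and $a'$. Hence
\begin{equation}\label{eq:cusp}
\Pr(a\text{ is not bounded})\ll\sum_c\big(T^{-2}(Ry)^{1/2}+c/Q\big)\ll T^{-3}.
\end{equation}

\begin{lem}\label{lem:linnik}
Let $r>1$ divide $R$, let $1\leq H\leq R$, and let $m$ be an integer prime to $p$. Consider the bounded $a$ for which $h(a)$ is represented modulo $r$ by some $J\in M_2(\Z)$ with $\det J=m$ and $|J|\leq H$. Their number is at most $T^{O(1)}qH^2r^{-3}$.
\end{lem}
\begin{proof}
Put $P=\gamma J\gamma'^{-1}=\mat\alpha\beta c\delta$. Then
\[
\alpha\delta-\beta c=m,\qquad\beta\equiv c\equiv\delta-\eta\alpha\equiv0\pmod r.
\]
We have $n(-a/Q)Pn(a'/Q)=\mat{U/Q}{W/Q^2}{c}{V/Q}$, where
\[
U=\alpha Q-ca,\qquad V=\delta Q+ca',\qquad W=\beta Q^2+(\alpha a'-\delta a)Q-caa'.
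\]
These integers satisfy
\begin{equation}\label{eq:det}
UV-cW=mQ^2,\qquad\eta U+V=Q(\eta\alpha+\delta)+c(a'-\eta a).
\end{equation}

For a point $\zeta$ of the upper half plane, let $b_\zeta\in\SL(\mathbb R)$ be the upper triangular matrix with positive diagonal which sends $i$ to $\zeta$. The matrices $b_z^{-1}Pb_{z'}$ and $b_w^{-1}Jb_{w'}$ agree up to rotations on both sides, so their entries are $O(HT^4)$. Since $T^{-1}\leq QRy\leq T$, we obtain
\[
|U|,\ |V|,\ |c|,\ |W|\leq X:=HT^6Q.
\]

Next, $(\eta\alpha+\delta)^2\equiv4\eta m\pmod{r^2}$. So $\eta\alpha+\delta$ has at most two values modulo $r^2$, and we fix one of them. This fixes $\alpha$ modulo $r$. By \eqref{eq:det}, it also fixes $\eta U+V$ modulo $Qr^2$. Finally we fix $p^e=\gcd(c,Q)$, which divides both $U$ and $V$. If $cW\neq0$, then \eqref{eq:det} and the divisor bound leave $p^{o(1)}$ values of $c$ for each pair $(U,V)$.

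\emph{Case 1: $p^e\leq R^{20}$.} Here $v_p(c)=e$. If $W=0$, then $Q/p^e$ divides $a^2$, which happens for at most $qR^{-3}$ values of $a$. Suppose that $W\neq0$. The pair $(U,V)/p^e$ lies in a fixed translate of the lattice
\[
\{(u,v)\in\Z^2:\eta u+v\equiv0\bmod Qr^2/p^e\}.
\]
As $\eta$ is not exceptional, its non-zero vectors are longer than $R^5$. So the number of pairs $(U,V)$ is
\[
\ll1+\frac{X}{p^eR^5}+\frac{X^2}{p^eQr^2}.
\]
Given $U$ and $c$, the congruence $ca\equiv\alpha Q-U\pmod{Qr}$ leaves at most $Rp^e/r$ values of $a$. The total is at most
\[
p^{o(1)}\big(R^{21}+XR^{-4}+RX^2/(Qr^3)\big)\leq T^{O(1)}qH^2r^{-3}.
\]

\emph{Case 2: $p^e>R^{20}$ and $c\neq0$.} Since $p^e\mid U$ and $V\equiv-\eta U\pmod Q$, there are at most $p^{o(1)}(X/p^e)(X/Q)$ triples $(U,V,c)$ with $W\neq0$. The same bound holds for $W=0$, because then $UV=mQ^2$ and $p^e\mid c$.

Fix a triple, and put $s=(\eta U+V)/Q\in\Z_p$. By \eqref{eq:det}, $s\equiv\eta\alpha+\delta\pmod{p^e}$, and therefore
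\[
\alpha(s-\eta\alpha)\equiv m\pmod{p^e}.
\]
This congruence has at most $2p^{e/2}$ solutions $\alpha$ modulo $p^e$. Each of them determines $ca$ modulo $Qp^e$. Since $p^{v_p(c)}\leq p^eX/Q$, it leaves $O(RX/Q)$ values of $a$. The total is at most $p^{o(1)}q(X/Q)^3p^{-e/2}\leq T^{O(1)}qR^{-7}$.

\emph{Case 3: $c=0$.} Then $\alpha\delta=m$ and $|m|\leq2R^2$. So there are $p^{o(1)}$ pairs $(\alpha,\delta)$, and $v_p(\eta\alpha-\delta)<n/2$ because $\eta$ is not exceptional. The residue $(\eta\alpha-\delta)a\equiv W/Q\pmod Q$ takes $O(X/Q)$ values. The number of $a$ is at most $p^{o(1)}(X/Q)Rq^{1/2}\leq T^{O(1)}qR^{-3}$.
\end{proof}

\begin{cor}\label{cor:position}
If $\mathcal B\subset\PGL(\Z/R)$ has at most $T^{O(1)}R$ elements, then
\[
\Pr(a\text{ is bounded and }h(a)\in\mathcal B)\leq T^{O(1)}R^{-1/4}.
\]
\end{cor}
\begin{proof}
By Minkowski's theorem, each lattice $\Lambda_h$ contains a non-zero matrix with entries at most $R^{3/4}$. Choose one, and write it as $p^jJ$ with $J\not\equiv0\pmod p$. Then $J$ represents $h$ modulo $r=R/p^j>1$. In particular $p\nmid\det J$. Also $|J|\leq H=R^{3/4}p^{-j}$.

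If $p^j<R^{1/4}$, Lemma \ref{lem:linnik} shows that this single $h$ has probability at most $T^{O(1)}R^{-3/2}p^j\leq T^{O(1)}R^{-5/4}$. We sum this over $\mathcal B$. For each $j$ with $p^j\geq R^{1/4}$, we instead sum the lemma over the $O(H^2)$ possible determinants. All $h$ with this value of $j$ together have probability at most $T^{O(1)}H^4r^{-3}=T^{O(1)}p^{-j}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mixing}}
Replace $a$ by $a+Qb$ and average over $b$ modulo $R$. This gives $C(\eta,y)=\EE_a\mathcal K(a)$, where
\[
\mathcal K(a)=\EE_{b\bmod R}F\Big(\frac{z+b}R\Big)\overline{F\Big(\frac{z'+\eta b}R\Big)}.
\]
Now $F((z+b)/R)=\im(z)g_{u_0,(1:b)}(z)$. Up to a factor of modulus one which is independent of $b$, this equals $\im(w)g_{u_0\gamma,x}(w)$, where $x=(1:b)\gamma$. Moreover $(1:\eta b)\gamma'=xh(a)$. Define
\[
\Psi(x)=T^{-1}\im(w)\overline{g_{u_0\gamma,x}(w)}
\]
if $x\not\equiv(0:1)\gamma\pmod p$, and $\Psi(x)=0$ otherwise. Then $|\Psi|\leq1$, and
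\[
|\mathcal K(a)|=(1+1/p)\,T\,\im(w')\,|G_{u_0\gamma',h(a)}(w')|.
\]

Suppose that $a$ is bounded and $|\mathcal K(a)|\geq T^{-1}$. By Cauchy's estimate, the functions $\im(w)g_{u,x}(w)$ have gradient $O(T)$ on $\im w\geq1/2$. Move $w$ and $w'$ to the nearest points of a fixed $T^{-5}$-net of $\{w\in\cF:\im w\leq T^4\}$. This changes the last display by $O(T^{-3})$. After this move we therefore have $G(w',h(a))\geq T^{-3}$.

There are $T^{O(1)}$ choices for the two points of the net, for $u_0\gamma$, and for $(0:1)\gamma$ modulo $p$. These data determine $\Psi$ and $w'$. By Proposition \ref{prop:large}, $h(a)$ lies in a set $\mathcal B$ of size at most $T^{O(1)}R$ which does not depend on $a$. Since $|\mathcal K(a)|\leq T^2$ always, \eqref{eq:cusp} and Corollary \ref{cor:position} give
\[
C(\eta,y)\ll T^{-1}+T^{O(1)}R^{-1/4}.
\]
This is $O(T^{-1})$, because $R$ is a sufficiently large power of $T$.\qed

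\subsection{Proof of Theorem \ref{thm:analytic}(1)}\label{subsec:second}
Put $y_0=1/(q\sqrt N)$. Uniformity in the level requires the following bound on the diagonal.

\begin{lem}\label{lem:diagonal}
For $y\geq y_0$ we have $C(1,y)\leq p^{o(1)}$.
\end{lem}
\begin{proof}
The Fourier expansion gives
\begin{equation}\label{eq:fourier}
C(\eta,y)=y^2\sum_{m\equiv\eta m'\bmod q}a_m\overline{a_{m'}}e^{-2\pi(m+m')y}.
\end{equation}
For $y\geq1/q$, the lemma follows from the bound for $a_m$.

Let $y_0\leq y\leq1/q$. The function $\phi=|F|^2$ on $Y_0(N)$ is bounded by $T^2$ and has hyperbolic Lipschitz constant $O(T^2)$. Let $\phi_q$ be its average over the $q$-th Hecke correspondence, which has the same properties. By positivity, $C(1,y)\leq2\phi_q(iqy)$.

On functions of mean zero, this averaging operator has $L^2$-norm $O(q^{-1/5})$, by the bound of Gelbart--Jacquet \cite{gj} towards the Ramanujan conjecture. Consider the region $T^{-1}\leq\im z\leq1$. A unit disc centred there maps at most $T^{O(1)}$-to-one to $Y_0(N)$. The Lipschitz bound therefore shows that $\phi_q$ differs from its mean by at most $T^{O(1)}q^{-1/10}\leq1$ throughout the region. Finally, $\int_0^1\phi_q(x+i)\,dx$ is an average of integrals $\int_0^1\phi(x+iy')\,dx$ with $y'\geq1/q$. Each of them is at most $p^{o(1)}$, by Parseval's identity. Hence $\phi_q\leq p^{o(1)}$ on the region.
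\end{proof}

If $\eta$ is not exceptional, we claim that
\begin{equation}\label{eq:nonexc}
|C(\eta,y)|\leq p^{-1+o(1)}\qquad(y_0\leq y\leq p).
\end{equation}
For $y\leq p/q$ this is Proposition \ref{prop:mixing}. For larger $y$ we use \eqref{eq:fourier}. The lattice $m\equiv\eta m'\pmod q$ has $O(X/R^5+X^2/q)$ non-zero points of size at most $X$. This gives $|C(\eta,y)|\leq p^{o(1)}(R^{-5}+1/(qy))$, as required.

Let $\delta>0$. By Lemma \ref{lem:pencil} with $z=0$, at most $p^\delta$ elements are exceptional if $n$ is large. For these we use $|C(\eta,y)|\leq C(1,y)$. By Lemma \ref{lem:diagonal} and \eqref{eq:nonexc},
\[
\EE_{a\bmod q}\Big|\sum_\eta\chi(\eta)F(\eta a/q+iy)\Big|^2\leq p\sum_\eta|C(\eta,y)|\leq p^{1+\delta+o(1)}\qquad(y_0\leq y\leq p).
\]
We have $\Phi_g(x+iy_0)=2\pi\int_{y_0}^\infty F(x+iy)\,dy/y$, and the range $y>p$ is exponentially small. Minkowski's inequality gives
\[
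\EE_{a\bmod q}\Big|\sum_\eta\chi(\eta)\Phi_g(\eta a/q+iy_0)\Big|^2\leq p^{1+\delta+o(1)}.
\]
The same bound holds for $(g^*,\overline\chi)$, and restricting to units at most doubles the average. Now apply \eqref{eq:fricke} with $y=y_0$, noting that $(\eta a)^\#=\eta^{-1}a^\#$. We obtain $\EE|\cD|^2\leq4\EE|S|^2\leq p^{1+\delta+o(1)}$.\qed

\section{The probability of non-vanishing}\label{sec:nonzero}
Fix a small $\delta>0$, and let $n$ be large in terms of $A$ and $\delta$. In this section $a$ runs over the units modulo $q$, and $\ell$ over the primes in $(p,2p]$.

\subsection{Fourier coefficients}
For $\xi\in\Z_p^\times$ put $\widehat S(\xi)=\EE_aS(a)e(-\xi a/q)$. Averaging over $t$ shows that
\begin{equation}\label{eq:Dhat}
\EE_{a,t}\,\cD(a,t)e(-\xi a/q)=\widehat S(\xi).
\end{equation}
Also $|\widehat S(\eta\xi)|=|\widehat S(\xi)|$ for $\eta\in\Delta$.

\begin{lem}\label{lem:signal}
There is an integer $1\leq w\leq p^\delta$ with $\sum_\ell|\widehat S(\ell/w)|\geq p^{1/2-2\delta}$.
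\end{lem}
\begin{proof}
Put $r(x)=\EE_ae(xa/q)$. It vanishes unless $q/p$ divides $x$, and $r(0)=1$. We compute $\EE_a\Phi_g(a/q)e(-\xi a/q)$ from \eqref{eq:fricke} with $y=q^{-3/2}$. The second term produces Kloosterman sums of size at most $2\sqrt q$, and contributes at most $N^{1/2}q^{-1/4+o(1)}$. The first term is
\[
\sum_m\frac{a_m}{m}e^{-2\pi my}r(m-\xi).
\]
Here the $m\geq q/p$ contribute at most $pq^{-1/4+o(1)}$, and at most one smaller $m$ occurs. Thus
\[
\EE_a\Phi_g(a/q)e(-\xi a/q)=\sum_{m\leq p^{10}}\frac{a_m}mr(m-\xi)+O(p^{-4}).
\]
Put $\omega(x)=\sum_\eta\chi(\eta)r(x-\eta^{-1})$. Then $|\omega|\leq1$ and $\omega(1)=1$, and $\omega(x)=0$ unless $x$ is congruent modulo $q/p$ to an element of $\Delta$. Summing over $\eta$ gives
\begin{equation}\label{eq:Shat}
\widehat S(\xi)=\sum_{m\leq p^{10}}\frac{a_m}m\,\omega(m/\xi)+O(p^{-3}).
\end{equation}

Let $\cE$ be the set of positive rationals, with numerator and denominator at most $p^{11}$, which are congruent modulo $q/p$ to an element of $\Delta$. Each element of $\Delta$ accounts for at most one of them. So $|\cE|\leq p^{\delta/4}$, by Lemma \ref{lem:pencil}.

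The elements of $\cE$ other than $1$ might cancel the main term. We avoid this by the choice of $w$. Put $c_w=\sum_{m\leq p^8}(a_m/m)\omega(mw)$. Let $b(w)$ be the Dirichlet inverse of $a_m/m$, so that $|b(w)|\leq d(w)w^{-1/2}$. Grouping the terms according to $mw$, we find
\[
\sum_{w\leq p^\delta}b(w)c_w=1+O\big(|\cE|p^{-\delta/2+o(1)}\big)=1+o(1).
\]
Hence $|c_w|\geq p^{-\delta}$ for some $w\leq p^\delta$. Fix such a $w$.

Discard the $O(|\cE|)$ primes $\ell$ which divide the numerator or denominator of an element of $\cE$. For any other $\ell$, a non-zero term of \eqref{eq:Shat} with $\xi=\ell/w$ has $m=\ell m'$ and $\ell\nmid m'$. At most $|\cE|$ of these terms have $m'>p^8$. Therefore
\[
\widehat S(\ell/w)=(a_\ell/\ell)c_w+O(p^{-3}).
\]
Assumption \ref{assu} with $x=p$ finishes the proof.
\end{proof}

\subsection{Additive relations}
\begin{lem}\label{lem:energy}
The congruence
\[
\ell_1\eta_1+\ell_2\eta_2\equiv\ell_3\eta_3+\ell_4\eta_4\pmod q
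\]
has $O(p^{4+3\delta})$ solutions in primes $\ell_i\in(p,2p]$ and $\eta_i\in\Delta$.
\end{lem}
\begin{proof}
We sort the quadruples $(\eta_i)$ by the dimension $s$ of the $\Q$-span of their solutions $(\ell_i)$.

Suppose that $s=1$. Two distinct vectors of primes are proportional only if both are constant. So either there is just one solution, or $\eta_1+\eta_2\equiv\eta_3+\eta_4$ and there are at most $p$. The second case occurs for at most $p^3$ quadruples. The contribution is at most $2p^4$.

Suppose that $s=2$. Two suitable coordinates determine a solution, so there are at most $p^2$ solutions. Elimination between two independent solutions expresses non-zero multiples of two of the $\eta_i$ in terms of the other two. The coefficients are integers of size $O(p^2)$. Choose the other two in at most $p^2$ ways, and apply Lemma \ref{lem:pencil} with $z$ their ratio. This gives $O(p^{2+2\delta})$ quadruples.

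Suppose that $s\geq3$. There are at most $p^3$ solutions, since three primes determine the fourth. Elimination expresses non-zero multiples of three of the $\eta_i$ as multiples of the remaining one, with coefficients $O(p^3)$. Lemma \ref{lem:pencil} gives $O(p^{1+3\delta})$ quadruples.
\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}(2)}\label{subsec:holder}
Take $w$ from Lemma \ref{lem:signal}. Let
\[
\mathcal T(a)=\sum_\ell\sum_{\eta\in\Delta}\theta_{\ell,\eta}\,e(\ell\eta w^{-1}a/q),
\]
where $\theta_{\ell,\eta}$ has modulus one and the same argument as $\widehat S(\ell\eta/w)$. By \eqref{eq:Dhat}, $\EE\,\cD\overline{\mathcal T}\gg p^{3/2-2\delta}$. Extending the average to all residues and using Lemma \ref{lem:energy}, we get $\EE|\mathcal T|^4\ll p^{4+3\delta}$. H\"older's inequality and part (1) now give
\[
p^{3/2-2\delta}\ll(\EE|\cD|^2)^{1/2}(\EE|\mathcal T|^4)^{1/4}\Pr(\cD\neq0)^{1/4}\ll p^{3/2+2\delta}\Pr(\cD\neq0)^{1/4}.
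\]
So $\Pr(\cD\neq0)\gg p^{-16\delta}$, and it suffices to take $\delta<\varepsilon/16$.\qed

\section{The vanishing of $\mu$-invariants}\label{sec:proofs}
\begin{prop}\label{prop:norm}
Fix $f$, $A$ and $\delta>0$. Fix $n$ large in terms of $A$ and $\delta$, and let $p$ be sufficiently large. For all $\psi$ and $\chi$ as in Theorem \ref{thm:main}, there are units $a\equiv a'\pmod{p^{n-1}}$ such that $d=\Theta_n(a)-\Theta_n(a')$ satisfies
\[
\sum_{v\mid p}\frac{[K_v:\Q_p]}{[K:\Q]}\,v(d)\leq\frac{\log(Mp)}{2\log p}+\delta.
\]
\end{prop}
\begin{proof}
Every conjugate of $f\otimes\psi$ has level at most $p^{2A+1}$ and satisfies Assumption \ref{assu}. Let $d=\Theta_n(a)-\Theta_n(a+tq/p)$, and let $\iota$ run over the complex embeddings of $K$. By \eqref{eq:theta} and Theorem \ref{thm:analytic},
\[
\EE_{a,t}\EE_\iota|\iota d|^2\ll_fMp^{1+\delta/2},\qquad\Pr(d\neq0)\geq p^{-\delta/2}.
\]
So some non-zero $d$ has $\EE_\iota|\iota d|^2\ll_fMp^{1+\delta}$. The inequality of arithmetic and geometric means gives
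\[
|\Nm_{K/\Q}d|^{1/[K:\Q]}\leq(Mp)^{1/2}p^\delta.
\]
The norm is a non-zero integer, and its valuation at $p$ is $\sum_v[K_v:\Q_p]v(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Proposition \ref{prop:norm} and Lemma \ref{lem:criterion}. For (2), take $A=1$ and $\delta=\varepsilon/4$, so that $v(d)<1$. The orders of $\psi$ and $\chi$ are less than $p$. So $p$ is unramified in $K$ when it is large, and $v(d)=0$. Lemma \ref{lem:criterion} applies with $C=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twists}]
Let $N_E$ be the conductor of $E$. Write $D=D_0D_1$ as a product of fundamental discriminants, where $D_1$ is prime to $2N_E$ and $D_0$ is supported on $2N_E$. There are finitely many curves $E^{D_0}$. So we may assume that $D$ is prime to $N_E$.

Let $f$ be the newform of $E$, let $\psi$ be the quadratic character of $D$, and let $\chi=1$. Then $K=\Q$. The twist by $D$ of a short Weierstrass model with good reduction at $p$ again has good reduction at $p$. Hence $\Omega^\pm/\tau(\psi)$ is the N\'eron period of $E^D$ up to a $p$-adic unit, once $p$ is large in terms of $E$.

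Proposition \ref{prop:norm}, with $A=1$ and $\delta=\varepsilon/4$, gives a difference $d$ prime to $p$ at each of two consecutive levels $n$ and $n+1$. Here $n$ depends only on $\varepsilon$. Lemma \ref{lem:criterion} proves the theorem with $C=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Take $\chi=1$. The cusps with denominator $p^n$ are all equivalent under $\Gamma_0(N)$, so $\cD$ is a period of $2\pi ig(z)\,dz$. It is real because $-1\in\Delta$. Thus $d=\cD/\Omega$ is an integer.

Choose $\delta>0$ with $\frac12+\delta+\frac1{2+\varepsilon}<1$. Apply Theorem \ref{thm:analytic} with $A=\max(1,1/\varepsilon)$ and with $\delta$ in place of $\varepsilon$. At each of two consecutive levels depending only on $\varepsilon$, it gives a value with $0<|\cD|\leq p^{1/2+\delta}$. Since $\Omega^{-1}\leq p^{1/(2+\varepsilon)}$, we have $0<|d|<p$.

We may assume $p>163$, so that $E[p]$ is irreducible \cite{mazur}. Then the symbols $\operatorname{Re}\Phi_g(a/p^n)/\Omega$ are $p$-integral, and $\Omega$ is the N\'eron period up to a $p$-adic unit; see \cite{mazur} and \cite[\S3]{gv}. The proof of Lemma \ref{lem:criterion} uses only $p$-integrality. It therefore applies to this normalization and gives the theorem.
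\end{proof}

\end{document}
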